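\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[colorlinks]{hyperref}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{lemma}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\theoremstyle{remark}
\newtheorem{EG}[Thm]{Example}
\numberwithin{equation}{section}

\newcommand{\ot}{\otimes}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathbb H}
\newcommand{\RR}{\mathbb R}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cX}{\mathcal X}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\newcommand{\vC}{\check{\mathrm C}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
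\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Kos}{Kos}

\begin{document}
\title[The rank of rigid matrix factorizations]{Riemann-Roch and the rank of rigid matrix factorizations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a non-contractible rigid matrix factorization of an isolated hypersurface singularity in $n$ variables has rank at least $\exp(n^{2/3}/81)$. No grading is assumed, and the bound depends neither on the singularity nor on the characteristic. This is a partial result towards the conjecture of Buchweitz, Greuel and Schreyer. It follows from an inequality for the Euler pairing of arbitrary matrix factorizations of small rank. To prove the inequality we attach a volume to a matrix factorization. A cyclic Riemann-Roch formula bounds the Euler pairing from above in terms of the volume, and line bundles with Chebyshev roots bound the endomorphism cohomology from below.
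\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main results}
Let $(Q,\fm)$ be a regular local ring of dimension $n\ge1$ which contains a field, and let $w\in\fm$. A matrix factorization of $w$ is a finite free $\ZZ/2$-graded $Q$-module $E$ with an odd endomorphism $\delta_E$ such that $\delta_E^2=w$. Its \emph{rank} is $\rk E^0+\rk E^1$. We write $\Ext^i(E,E')$, $i\in\ZZ/2$, for the cohomology of the complex $\Hom_Q(E,E')$. When it has finite length, we put
\begin{align*}
\chi(E,E')&=\len\Ext^0(E,E')-\len\Ext^1(E,E'),\\
h(E,E')&=\len\Ext^0(E,E')+\len\Ext^1(E,E').
\end{align*}
The lengths are always finite if $w\neq0$ and $Q/(w)$ is an isolated singularity.

\subsubsection{An inequality for the Euler pairing}
In characteristic zero the Hirzebruch-Riemann-Roch theorem expresses $\chi(E,E')$ through the Chern characters of $E$ and $E'$. It is due to Polishchuk and Vaintrob \cite{PV} for isolated singularities and to Choa, Kim and Sreedhar \cite{CKS} for Landau-Ginzburg models on quotient Deligne-Mumford stacks. The formula leaves open how large a matrix factorization has to be in order to carry a given Euler characteristic. Our first theorem addresses this question.

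\begin{Thm}\label{thm: main}
Let $E$ and $E'$ be matrix factorizations of $w$ of rank at most $r$, where $r\ge2$ and $16\log r\le n$. Suppose that $\Ext^*(E,E)$ has finite length. Then
\[
|\chi(E,E')|\ \le\ \left(\frac{2^{19}(\log r)^3}{n^2}\right)^{n} h(E,E).
\]
\end{Thm}

Taking $E'=E$, we see that if $\log r$ is small compared with $n^{2/3}$, then $\Ext^1(E,E)$ has nearly the same length as $\Ext^0(E,E)$.

\subsubsection{Rigid matrix factorizations}
Buchweitz, Greuel and Schreyer \cite[Conjecture A]{BGS} conjectured an exponential lower bound for the rank of a nonfree maximal Cohen-Macaulay module over a hypersurface. For an irreducible isolated singularity their conjecture implies that every non-contractible matrix factorization has rank at least $2^{\lceil n/2\rceil}$; see \cite[Conjecture 1.1]{BW}.

We call $E$ \emph{rigid} if $\Ext^1(E,E)=0$. For $w\ne0$ this says that the corresponding maximal Cohen-Macaulay module $M$ has $\Ext^1_{Q/(w)}(M,M)=0$. The basic extremal examples for the conjecture are rigid. Namely, if $w=\sum_{i=1}^{n/2}a_ib_i$ for a system of parameters $a_1,b_1,a_2,b_2,\dots$, then the Koszul factorization is rigid of rank $2^{n/2}$. Rigidity is preserved by finite flat pullbacks, by exterior tensor products and by autoequivalences.

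\begin{Thm}\label{thm: rigid}
Let $E$ be a non-contractible matrix factorization of $w$ such that $\Ext^*(E,E)$ has finite length. If $E$ is rigid, then
\[
\rk E\ \ge\ \exp\big(n^{2/3}/81\big).
\]
More generally, if $h(E,E)\le C^n|\chi(E,E)|$ for some $C\ge1$, then
\[
\rk E\ \ge\ \exp\big(n^{2/3}/(81\,C^{1/3})\big).
\]
\end{Thm}

There is a version for the Landau-Ginzburg models of \cite{CKS}. The \emph{support} of a matrix factorization is the closed locus where it is not locally contractible.

\begin{Cor}\label{cor: stack}
Let $\cX$ be a smooth connected Deligne-Mumford stack of finite type over a field, and let $E$ be a matrix factorization of a regular function on $\cX$. Let $\mathcal Z$ be an irreducible component of the support of $E$, of codimension $n$ in $\cX$. If the odd cohomology sheaf of $\mathcal End(E)$ vanishes at the generic point of $\mathcal Z$, then $\rk E\ge\exp(n^{2/3}/81)$.
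\end{Cor}

These results fall short of the conjecture in three ways. The exponent is $n^{2/3}$ instead of $n$. We bound the rank of $E$ and not that of the module $M$. Finally, Theorem~\ref{thm: rigid} says nothing when $\chi(E,E)=0$, which by duality includes all isolated singularities with $n$ odd. We have not tried to optimize the constants.

The conjecture holds for quadrics by Kn\"orrer periodicity \cite{Kn}, and Erman \cite{Er} proved it for generic polynomials of given degree and strength. Polishchuk \cite{Po} derived exponential bounds for certain graded factorizations from the Lefschetz number of an involution. For Ulrich bundles on smooth complex hypersurfaces, Lopez, Raychaudhury and Takahashi \cite{LRT} gave a linear bound. Dhillon, Ramanathan and Visscher \cite{DRV} gave an exponential bound for each fixed degree, which is the conjectured one when the degree is even. For arbitrary $w$, the best published bound that we know of, with or without rigidity, is the linear bound of Bruns \cite{Br}.

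\subsection{On the proofs and related works}

\subsubsection{The volume}
For a \emph{bounded} free complex $G$ with finite length cohomology, Walker \cite{Wa} compared the second Adams operation with the elementary inequality
\begin{equation}\label{eqn: walker}
h(G\ot G)\le\rk G\cdot h(G),
\end{equation}
where $h$ is the total length of the cohomology. When $2$ is invertible, this gives $\rk G\cdot h(G)\ge2^n|\chi(G)|$. Adams operations are available for matrix factorizations \cite{BMTW}. However, Walker's bound is false for $\ZZ/2$-graded complexes; see Example~\ref{eg: flux}. The reason is that the proof of \eqref{eqn: walker} uses a free flag in the sense of \cite{ABI}. A flag is also assumed in the theorem of VandeBogert \cite{Va} in characteristic two.

We replace \eqref{eqn: walker} by two estimates involving a third quantity. On a blow-up of $\Spec Q$ the differential of $A=\End(E)$ has a Smith normal form, and its last elementary divisor has a local volume $\nu(A)\geq1$. With $\Lambda=2\log r$ we prove
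\[
|\chi(E,E')|\le(11\Lambda)^n\,\frac{\nu(A)}{n!},\qquad
h(E,E)\ge\left(\frac{n^2}{2^{12}\Lambda^2}\right)^n\frac{\nu(A)}{n!}.
\]
Both are proved in positive characteristic, where Frobenius pullback removes the lower order terms. Since no constant depends on the characteristic, their quotient gives Theorem~\ref{thm: main} in characteristic zero as well.

\subsubsection{The upper bound}
We use the cyclic permutation of $G^{\ot\ell}$ for a prime $\ell$ of size about $n/\Lambda$. Its Lefschetz number is $\ell^n\chi(G)$. This is the eigenvalue formula for the cyclic Adams operations of \cite{BMTW}, and the factor $\ell^n$ is the denominator which the formula of \cite{CKS} assigns to a twisted sector of a cyclic permutation orbifold. We bound the cohomology of $G^{\ot\ell}$ by a theorem of Brian\c con-Skoda type for complexes. Its proof on a blow-up is in the tradition of Lipman and Teissier \cite{LT}, and it uses a special case of Bhatt's splitting theorem \cite{Bh}.

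\subsubsection{The lower bound}
We tensor $A$ with a complex made from line bundles on a product of projective lines. Such line bundles were used by Eisenbud and Schreyer \cite{ES} to construct supernatural bundles, and pairing them with free complexes is the basic device of Boij-S\"oderberg duality \cite{ES,EE}. We use $2n$ lines. Half of them have their roots at Chebyshev nodes, which concentrates the cohomology in the degrees where the unit of $A$ detects it. The other half keep the Betti numbers of the complex small. The detection rests on a local form of the orthogonality estimate of Boucksom, Demailly, P\u aun and Peternell \cite{BDPP}.

\subsection{Conventions and notation}
In \S\S~\ref{sec: periodic}--\ref{sec: lower} we take $Q=k[[x_1,\dots,x_n]]$ with $k$ algebraically closed and $n\ge2$. From \S~\ref{sub: frob} to the end of \S~\ref{sec: lower} the field $k$ has characteristic $p>0$, and $q$ denotes a power of $p$.

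A \emph{periodic complex} is a $\ZZ/2$-graded complex of finite free $Q$-modules. A \emph{bounded complex} is $\ZZ$-graded, with finitely many nonzero terms, which need not be finitely generated. Its grading is reduced modulo $2$ when we tensor it with a periodic complex. We write $\rk G$ for the total rank of a complex, $h(G)$ for the total length of its cohomology, and $\chi(G)$ for the alternating sum of the lengths. The Koszul complex is denoted by $\Kos$, the alternating \v Cech complex of a fixed finite affine cover by $\vC$, and the multiplicity of an $\fm$-primary ideal $\fa$ by $e(\fa)$. Logarithms are natural.

\section{Periodic complexes and punctual algebras}\label{sec: periodic}

\subsection{Tensor products with bounded complexes}

\begin{lemma}\label{lem: bounded}
Let $P\to Q$ be a flat ring homomorphism, $G$ a periodic complex, and $C$ a bounded complex of $P$-modules.
\begin{enumerate}
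\item The functor $G\ot_P-$ preserves quasi-isomorphisms of bounded complexes.
\item We have $h(G\ot_PC)\le\rk G\cdot\len(Q\ot_PH(C))$.
\item If $C$ is finite free, then $h(G\ot_PC)\le\rk C\cdot h(G)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The functor is exact. A bounded acyclic complex has a finite filtration whose quotients are cones of identity maps, which proves (1). For (2) filter $C$ by its canonical truncations and use (1). For (3) filter $C$ by its stupid truncations.
\end{proof}

\begin{EG}\label{eg: flux}
Let $n=3$ and let $\iota_1,\iota_2,\iota_3$ be the contractions on $G=Q\ot\bigwedge k^3$. The operator $\sum x_i\iota_i+\iota_1\iota_2\iota_3$ is odd and has square zero. Filtering by exterior degree shows that $H(G)=k$. After a contractible summand is split off, $G$ has rank $6<2^3$. Thus Walker's bound fails for periodic complexes. For examples of this kind see \cite{ABI,BV}.
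\end{EG}

\subsection{Punctual algebras}

\begin{Def}
A \emph{punctual algebra} is a nonzero periodic complex $(A,d)$ with the structure of a unital dg $Q$-algebra, such that $d(A)\subset\fm A$ and $h(A)<\infty$. An \emph{$A$-complex} is a periodic complex with the structure of a left dg $A$-module.
\end{Def}

A matrix factorization $E$ is \emph{reduced} if $\delta_E(E)\subset\fm E$. If $E\ne0$ is reduced and $h(E,E)<\infty$, then $A=\End(E)^{op}$ is a punctual algebra and $\Hom(E,E')$ is an $A$-complex.

\begin{lemma}\label{lem: rank}
Let $A$ be a punctual algebra. Then $A^0$ and $A^1$ have the same rank $s$, the differential has rank $s$ at every point of the punctured spectrum, and $n\le s$.
\end{lemma}

\begin{proof}
The ideal $I=\{u\in Q: u\cdot1\in d(A)\}$ contains a power of $\fm$. Hence $A$ is contractible at every nonmaximal prime, which gives the first two claims. By Nakayama's lemma $1\notin\fm A$, so there is a linear form $\lambda:A^0\to Q$ with $\lambda(1)=1$. The ideal $\lambda(d(A^1))$ has $s$ generators and lies between $I$ and $\fm$. Krull's height theorem gives $n\le s$.
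\end{proof}

The next lemma recovers the cohomology from two Artinian quotients.

\begin{lemma}\label{lem: artinian}
Let $A$ be a punctual algebra and let $u_1,\dots,u_n$ be a system of parameters with $u_i\cdot1\in d(A)$. Write $(u^j)=(u_1^j,\dots,u_n^j)$. For every $A$-complex $G$, reduction modulo $(u)$ gives an isomorphism
\[
H(G)\ \cong\ \operatorname{im}\big(H(G/(u^2)G)\to H(G/(u)G)\big).
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem: bounded} we may replace $G/(u^j)G$ by $\Kos(u^j)\ot G$. Let $\xi_i$ and $\xi_i'$ be the generators of $\Kos(u)$ and $\Kos(u^2)$, so that the comparison map sends $\xi_i'$ to $u_i\xi_i$. Choose $\sigma_i\in A^1$ with $d\sigma_i=u_i$. Then $\eta_i=\xi_i-\sigma_i$ and $\eta_i'=\xi_i'-u_i\sigma_i$ are cycles of $\Kos(u)\ot A$ and $\Kos(u^2)\ot A$. For $J\subset\{1,\dots,n\}$ let $\eta_J$ and $\eta_J'$ be their ordered products. By triangularity,
\[
\Kos(u)\ot G=\bigoplus_J\eta_JG,\qquad \Kos(u^2)\ot G=\bigoplus_J\eta'_JG,
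\]
and each summand is a subcomplex isomorphic to a shift of $G$. On the $J$-th summand the comparison map is multiplication by $\prod_{i\in J}u_i$. This is zero on cohomology unless $J$ is empty.
\end{proof}

\subsection{Frobenius pullback}\label{sub: frob}
From now on $k$ has characteristic $p>0$. For a periodic complex $G$ let $G_q$ be its base change along the $q$-th power map of $Q$. This map is flat and $\len(Q/(x_1^q,\dots,x_n^q))=q^n$. Hence
\begin{equation}\label{eqn: frob}
\rk G_q=\rk G,\qquad h(G_q)=q^nh(G),\qquad\chi(G_q)=q^n\chi(G).
\end{equation}
If $A$ is punctual and $G$ is an $A$-complex, then $A_q$ is punctual and $G_q$ is an $A_q$-complex.

\section{The volume of a punctual algebra}\label{sec: volume}

We fix a punctual algebra $A$ of rank $2s$.

\subsection{The last elementary divisor}\label{sub: divisor}
For $1\le j\le s$ let $I_j$ be the ideal of $j\times j$ minors of $d:A\to A$. It is $\fm$-primary by Lemma~\ref{lem: rank}. Let $Y\to\Spec Q$ be the normalized blow-up of an $\fm$-primary ideal such that each $I_j\cO_Y$ is invertible, say $I_j\cO_Y=\cO_Y(-D_j)$. Put
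\[
\Delta=D_s-D_{s-1}.
\]
Over a local ring of $Y$, row and column operations bring $d$ to the form $\operatorname{diag}(a_1,\dots,a_s,0,\dots,0)$, where $a_j$ divides $a_{j+1}$ and $a_1\cdots a_j$ generates $I_j$. Indeed, some entry generates $I_1$ and can serve as a pivot, and one continues by induction. So $\Delta$ is an effective Cartier divisor over the closed point, with local equation $a_s$. Since $A$ is generically exact, its cohomology over this local ring is the torsion submodule $\bigoplus_j\cO/(a_j)$ of the cokernel of $d$. Applying the Frobenius map to the matrices involved gives the same description for $A_q$, with $a_j^q$ in place of $a_j$. A unital algebra has the same annihilator as its unit, so we obtain the following.

\begin{lemma}\label{lem: ann}
The ideal $\cO_Y(-q\Delta)$ is the annihilator of the class of $1$ in the cohomology sheaf of $A_q\ot\cO_Y$. It kills the cohomology sheaf of $G\ot\cO_Y$ for every $A_q$-complex $G$.
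\end{lemma}

The ideals
\[
\fa_t=H^0(Y,\cO_Y(-t\Delta))\subset Q\qquad(t\ge1)
\]
do not depend on $Y$. They satisfy $\fa_t\fa_{t'}\subset\fa_{t+t'}$. Since $D_1\le\Delta\le D_s$ and $\fm^t$ is integrally closed, we have $I_s^t\subset\fa_t\subset\fm^t$. For any such graded family of $\fm$-primary ideals in a regular local ring containing a field, the two limits below exist and agree \cite{Mu,Cu}.

\begin{Def}
The \emph{volume} of $A$ is
\[
\nu(A)=\lim_{t\to\infty}\frac{n!\,\len(Q/\fa_t)}{t^n}=\lim_{t\to\infty}\frac{e(\fa_t)}{t^n}\ \ge\ 1.
\]
\end{Def}

\subsection{Orthogonality}\label{sub: orth}
Fix $t\ge1$. Let $g_1,\dots,g_n$ generate a reduction of $\fa_t$, and put
\[
P=k[g_1,\dots,g_n],\qquad\widehat P=k[[g_1,\dots,g_n]],\qquad e_t=e(\fa_t).
\]
We grade $P$ by $\deg g_i=1$. The ring $Q$ is free of rank $e_t$ over $\widehat P$, and so it is flat over $P$. Let $V\subset\Frac\widehat P$ be the valuation ring of the order of vanishing at the origin. Let $v_1,v_2,\dots$ be the finitely many extensions of this valuation to $\Frac Q$, normalized by $v_i(g_1)=1$. Let $n_i$ be the product of the ramification index and the residue degree of $v_i$. Since $V$ is excellent, its integral closure in $\Frac Q$ is finite over it, and
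\[
\textstyle\sum_in_i=e_t.
\]
Put $v_i(\Delta)=v_i(I_s)-v_i(I_{s-1})$. As $g_1\in\fa_t$, we have $t\,v_i(\Delta)\le1$. We call $v_i$ \emph{good} if $t\,v_i(\Delta)\ge\frac12$.

\begin{Prop}\label{prop: orth}
For all large $t$ we have $\sum_{v_i\text{ good}}n_i\ge e_t/2$.
\end{Prop}

\begin{proof}
We regard $\fm$-primary ideals as ideal sheaves on $\PP^n$ which are trivial away from the origin. Let $\overline Y$ be the normalized blow-up of $\PP^n$ along $I_1\cdots I_s\fa_t$, and take $Y=\overline Y\times_{\PP^n}\Spec Q$. Let $H$ be the pullback of a hyperplane. Define a $\QQ$-divisor $N$ by $\fa_t\cO_{\overline Y}=\cO(-tN)$, so that $N\ge\Delta$.

Fix $a$, independent of $t$, with $\fm^a\subset I_s$. An ideal containing $\fm^j$ becomes globally generated after twisting by $\cO(j)$. Therefore
\[
L=aH-N,\qquad L'=aH-D_s,\qquad L''=aH-D_{s-1}
\]
are nef. All $n$-fold intersection numbers of $L,L',L'',aH$ lie in $[0,a^n]$, and $L^n=a^n-e_t/t^n$. Polynomials of degree at most $aj$ surject onto $Q/\fa_j$, so
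\[
\vol(aH-\Delta)=a^n-\nu(A).
\]

Siu's inequality states that $\vol(B-B')\ge B^n-nB^{n-1}\cdot B'$ for nef $\QQ$-divisors $B,B'$ on a projective variety of dimension $n$; see \cite[Theorem 2.2.15]{La} and its proof, which works in any characteristic. For rational $0<\epsilon<1$ we apply it to
\[
B=(1-\epsilon)L+\epsilon(L'+aH),\qquad B'=\epsilon L''.
\]
Here $B-B'=L+\epsilon(N-\Delta)\le aH-\Delta$. Hence
\[
a^n-\nu(A)\ \ge\ a^n-\frac{e_t}{t^n}+n\epsilon\,L^{n-1}\cdot(N-\Delta)-c_0\epsilon^2,
\]
where $c_0$ depends only on $a$ and $n$. Letting first $t\to\infty$ and then $\epsilon\to0$, we find that the nonnegative number $L^{n-1}\cdot(N-\Delta)$ tends to zero as $t\to\infty$.

The $g_i$ define a proper generically finite morphism from $Y$ to the blow-up of $\Spec\widehat P$ at the origin. On each exceptional prime divisor of $Y$, the class $tL$ is the pullback of $\cO_{\PP^{n-1}}(1)$. The prime divisors which dominate $\PP^{n-1}$ correspond to the $v_i$, and their degrees over $\PP^{n-1}$ are the residue degrees. Thus
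\[
\sum_in_i\big(1-t\,v_i(\Delta)\big)=t^nL^{n-1}\cdot(N-\Delta)=o(t^n).
\]
Every term on the left is nonnegative, and it exceeds $n_i/2$ if $v_i$ is not good. Since $e_t\ge t^n$, the claim follows.
\end{proof}

\subsection{Classes detected by the unit}
Fix $t$ as in Proposition~\ref{prop: orth}.

\begin{lemma}\label{lem: detect}
There is an integer $c\ge0$, independent of $q$, with the following property. Let $b$ be an integer with $1\le b\le q/2t$. Let $\widetilde M$ be a torsion-free graded $P$-module which is concentrated in positive degrees and has finite dimensional graded pieces. Put $M=\widetilde M/\widetilde M_{\ge b}$. Then the map
\[
Q\ot_PM\to H(A_q\ot_PM)
\]
induced by the unit has image of dimension at least $\frac{e_t}2\sum_{j<b-c}\dim\widetilde M_j$.
\end{lemma}

\begin{proof}
Let $\widehat V$ be the completion of $V$, let $V_i$ be the completed valuation ring of $v_i$, and put $S=\prod_{v_i\text{ good}}V_i$. Then $S$ is a free $\widehat V$-module of rank $e'\ge e_t/2$. The image of $Q$ spans $S[1/g_1]$ over $\widehat V[1/g_1]$, so we can choose $f_1,\dots,f_{e'}\in Q$ which form a basis. Put $S'=\bigoplus_\alpha\widehat Vf_\alpha$ and choose $c$ with $g_1^cS\subset S'$. These choices do not involve $q$.

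Let $v_i$ be good. The Smith form of \S~\ref{sub: divisor} shows that $H^0(A_q\ot V_i)$ is a module over $V_i/(a_s^q)$ in which the class of $1$ generates a free submodule. This ring is self-injective, so the submodule is a direct summand. The cycles form a direct summand of $A^0_q\ot V_i$, so the projection to $V_i/(a_s^q)$ extends to $A_q^0\ot V_i$. Moreover $v_i(a_s^q)=q\,v_i(\Delta)\ge b$. Taking all good $v_i$ together, we obtain a $Q$-linear map
\[
\lambda:A_q^0\to S/g_1^bS\qquad\text{with}\qquad\lambda(1)=1,\quad\lambda\circ d=0.
\]

Let $\kappa=k(g_2/g_1,\dots,g_n/g_1)\subset V$, so that $\widehat V=\kappa[[g_1]]$. The localization of $\widetilde M$ at the nonzero homogeneous elements of $P$ has the form $U\ot_\kappa\kappa[g_1^{\pm1}]$, and $\widetilde M_j$ embeds in $Ug_1^j$. This gives a $P$-linear embedding $\widetilde M\subset U\ot_\kappa\widehat V$. The rule $a\ot y\mapsto\lambda(a)y$ now defines a map
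\[
H^0(A_q\ot_PM)\to U\ot_\kappa S/g_1^bS.
\]
Suppose that $y_1,\dots,y_{e'}\in\bigoplus_{j<b-c}\widetilde M_j$ and that $\sum f_\alpha\ot y_\alpha$ maps to zero in $H(A_q\ot_PM)$. Then $\sum y_\alpha f_\alpha$ lies in $U\ot g_1^bS\subset U\ot g_1^{b-c}S'$. So each $y_\alpha$ lies in $U\ot g_1^{b-c}\widehat V$, which forces $y_\alpha=0$.
\end{proof}

\section{Cyclic Riemann-Roch and the upper bound}\label{sec: upper}

\subsection{The twisted sector of a cyclic power}

\begin{lemma}\label{lem: cyclic}
Let $A$ be a punctual algebra, $G$ an $A$-complex, and $\ell\ne p$ an odd prime. Then $h(G^{\ot\ell})\ge\ell^n|\chi(G)|$.
\end{lemma}

\begin{proof}
Let $Q'$ be the completed tensor product over $k$ of $\ell$ copies of $Q$, and let $G^{\boxtimes\ell}$ be the exterior tensor power of $G$ over $Q'$. The cyclic group $C_\ell$ acts on both. We apply Lemma~\ref{lem: artinian} to the punctual $Q'$-algebra $A^{\boxtimes\ell}$ and to $\ell$ copies of the parameters $u_i$. The Artinian quotients of $G^{\boxtimes\ell}$ are the tensor powers over $k$ of those of $G$. So the K\"unneth formula gives an equivariant isomorphism $H(G^{\boxtimes\ell})\cong H(G)^{\ot_k\ell}$.

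The ideal of the diagonal is generated by the space $W$ spanned by the differences $x_i^{(\alpha)}-x_i^{(\beta)}$. As a representation of $C_\ell$, the space $W$ is the sum of $n$ copies of each nontrivial character. By Lemma~\ref{lem: bounded}, $G^{\ot\ell}$ is equivariantly quasi-isomorphic to $G^{\boxtimes\ell}\ot_{Q'}\Kos(W)$. The filtration by Koszul degree is finite. Hence in the representation ring $\ZZ[z]/(z^\ell-1)$ of $C_\ell$ we have
\[
[H(G^{\ot\ell})]=[H(G)^{\ot_k\ell}]\cdot\sum_i(-1)^i\big[{\textstyle\bigwedge^i}W\big],
\]
where odd parts are counted with a minus sign.

Evaluate at a primitive $\ell$-th root of unity $\zeta\in\mathbb C$. The second factor becomes $\prod_{j=1}^{\ell-1}(1-\zeta^j)^n=\ell^n$. For the first factor choose a homogeneous basis of $H(G)$. The nonconstant basis tensors span copies of the regular representation, which contribute zero. As $\ell$ is odd, a constant tensor $y^{\ot\ell}$ is invariant and has the parity of $y$. So the first factor becomes $\chi(G)$. The left side becomes a signed sum of $h(G^{\ot\ell})$ roots of unity, and the inequality follows.
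\end{proof}

\subsection{A Brian\c con-Skoda theorem for complexes}
We keep the notation of \S~\ref{sub: divisor}.

\begin{lemma}\label{lem: split}
The map $Q\to\RR\Gamma(Y,\cO_Y)$ has a left inverse in the bounded derived category of $Q$.
\end{lemma}

\begin{proof}
This is a special case of \cite{Bh}; we include the short argument. The cone of the map has cohomology of finite length. So the kernel of
\[
H^n_\fm(Q)\to H^n_\fm(\RR\Gamma(Y,\cO_Y))
\]
has finite length. It is also stable under the Frobenius map. If it were nonzero, it would contain the socle class $(x_1\cdots x_n)^{-1}$, and hence all the classes $(x_1\cdots x_n)^{-q}$. These generate $H^n_\fm(Q)$, which has infinite length. So the kernel is zero, and by local duality $\Hom(\RR\Gamma(Y,\cO_Y),Q)\to\Hom(Q,Q)$ is surjective.
\end{proof}

\begin{lemma}\label{lem: skoda}
Let $G$ be an $A_q$-complex. Every cycle of $G$ which lies in $\fa_{nq}G$ is a boundary. Consequently $h(G)\le\rk G\cdot\len(Q/\fa_{nq})$.
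\end{lemma}

\begin{proof}
Put $\cL=\cO_Y(-q\Delta)$ and $\HH_j=H(G\ot_Q\vC(\cL^j))$. Let $\cH$ be the cohomology sheaf of $G\ot\cO_Y$. The \v Cech degree defines a finite decreasing filtration of $\HH_j$, whose $i$-th graded piece is a subquotient of $H^i(Y,\cH\ot\cL^j)$. The fibers of $Y\to\Spec Q$ have dimension less than $n$, so these pieces vanish unless $0\le i<n$.

By Lemma~\ref{lem: ann} the inclusion $\cL^{j+1}\subset\cL^j$ induces the zero map $\cH\ot\cL^{j+1}\to\cH\ot\cL^j$. Hence $\HH_{j+1}\to\HH_j$ raises the filtration by at least one, and $\HH_n\to\HH_0$ is zero. A cycle in $\fa_{nq}G=G\ot H^0(Y,\cL^n)$ defines a class in $\HH_n$, so its image in $\HH_0$ vanishes. But $H(G)\to\HH_0$ is injective by Lemmas~\ref{lem: split} and \ref{lem: bounded}(1). This proves the first claim. It follows that $H(G)\to H(G/\fa_{nq}G)$ is injective, which gives the second.
\end{proof}

\subsection{The upper bound}

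\begin{Prop}\label{prop: upper}
Let $A$ be a punctual algebra and $G$ an $A$-complex. Let $\Lambda>0$ satisfy $\rk G\le\exp\Lambda$ and $8\Lambda\le n$. Then
\[
|\chi(G)|\le(11\Lambda)^n\,\frac{\nu(A)}{n!}.
\]
\end{Prop}

\begin{proof}
By Bertrand's postulate the interval $(n/4\Lambda,\,n/\Lambda]$ contains two primes. They are odd because $n/4\Lambda\ge2$. Let $\ell$ be one of them which is different from $p$. The complex $G_q^{\ot\ell}$ is an $A_q$-complex through its first factor, and its rank is at most $\exp(\ell\Lambda)\le\exp n$. By \eqref{eqn: frob} and Lemmas~\ref{lem: cyclic} and \ref{lem: skoda},
\[
\ell^nq^n|\chi(G)|\ \le\ h(G_q^{\ot\ell})\ \le\ \exp(n)\cdot\len(Q/\fa_{nq}).
\]
Dividing by $\ell^nq^n$ and letting $q\to\infty$, we get $|\chi(G)|\le\exp(n)(n/\ell)^n\nu(A)/n!$. It remains to note that $n/\ell<4\Lambda$ and $4\exp(1)<11$.
\end{proof}

\section{Chebyshev complexes and the lower bound}\label{sec: lower}

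In this section $A$ is a punctual algebra, $t$ is as in Proposition~\ref{prop: orth}, and $P=k[g_1,\dots,g_n]$ is as in \S~\ref{sub: orth}.

\subsection{A complex on a product of lines}
Let $X=(\PP^1)^{2n}$, with affine coordinates $y_1,\dots,y_{2n}$. Choose distinct $c_1,\dots,c_n\in k$ and put
\[
s_\alpha=\prod_{i=1}^{2n}(y_i-c_\alpha)\in H^0(X,\cO(1,\dots,1))\qquad(1\le\alpha\le n).
\]
A monic polynomial of degree $2n$ can take arbitrary values at $c_1,\dots,c_n$. So the $s_\alpha$ are algebraically independent.

Fix integers $Z\ge0$ and $z_1,\dots,z_n\in[0,Z]$, and put $z_{n+i}=Z+i$ for $1\le i\le n$. For $j\in\ZZ$ let
\[
L_j=\cO(j+z_1-1,\ \dots,\ j+z_{2n}-1).
\]
By the K\"unneth formula its total cohomology has dimension
\[
\varphi(j)=\prod_{i=1}^{2n}|j+z_i|.
\]
For $j>0$ only $H^0$ is nonzero. For $-Z-n\le j\le-Z-1$ there is no cohomology at all. We let $g_\alpha$ act by multiplication by $s_\alpha$. Then
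\[
T=\bigoplus_{j\ge-Z}\vC(L_j)
\]
is a bounded complex of graded $P$-modules, with $\vC(L_j)$ in internal degree $j$.

\begin{lemma}\label{lem: betti}
For each integer $b\ge1$ there is a bounded complex $F$ of finite graded free $P$-modules with a map $F\to T$ which is a quasi-isomorphism in internal degrees less than $b$, such that
\[
\rk F\le\frac{(2n)!}{n!}\,(Z+b+2n)^{n+1}.
\]
\end{lemma}

\begin{proof}
Take a minimal graded free resolution of $T$, and let $F$ be the subcomplex spanned by its generators of degree less than $b$. The number of generators of degree $j$ is the dimension of the cohomology of $\Kos(g)\ot_PT$ in internal degree $j$. It is zero for $j<-Z$. For $j\ge-Z$ this part of $\Kos(g)\ot_PT$ is a subcomplex of $\vC(\Kos(s_1,\dots,s_n)\ot L_j)$. The quotient is built from the acyclic complexes $\vC(L_{j'})$ with $-Z-n\le j'\le-Z-1$. So the number of generators of degree $j$ equals
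\[
\dim\HH^*(X,\Kos(s_1,\dots,s_n)\ot L_j).
\]

We claim that in the derived category of $X$ the complex $\Kos(s_1,\dots,s_\alpha)$ is an iterated extension of $(2n)!/(2n-\alpha)!$ line bundles on subvarieties of the form
\[
\{y_{i_1}=c_1,\dots,y_{i_\alpha}=c_\alpha\}\cong(\PP^1)^{2n-\alpha},
\]
and that all their degrees lie in $[-\alpha,0]$. This is clear for $\alpha=0$. On such a subvariety $s_{\alpha+1}$ is a nonzero multiple of the product of the $2n-\alpha$ remaining factors $y_i-c_{\alpha+1}$. The cone of multiplication by $s_{\alpha+1}$ is therefore an iterated extension of the cones of these factors. Each of them is a line bundle on a divisor $\{y_i=c_{\alpha+1}\}$, and each degree has dropped by at most one. This proves the claim by induction.

For $-Z\le j<b$ we have $|j+z_i|\le Z+b+n$ for all $i$. Hence each of the $(2n)!/n!$ pieces of $\Kos(s_1,\dots,s_n)\ot L_j$ has total cohomology of dimension at most $(Z+b+2n)^n$. Summing over the $Z+b$ values of $j$ gives the bound.
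\end{proof}

\subsection{The basic inequality}

\begin{lemma}\label{lem: basic}
Let $1\le b\le q/2t$, and let $c$ and $F$ be as in Lemmas~\ref{lem: detect} and \ref{lem: betti}. Then
\[
\rk F\cdot q^nh(A)\ \ge\ \frac{e_t}2\sum_{0<j<b-c}\varphi(j)\ -\ e_t\cdot\rk A\sum_{-Z\le j\le0}\varphi(j).
\]
\end{lemma}

\begin{proof}
Put $\overline T=T/T_{\ge b}$ and $C=T/T_{>0}$. The module $\widetilde M=\bigoplus_{j>0}H^0(X,L_j)$ is torsion-free over $P$, since $X$ is integral and the $s_\alpha$ are algebraically independent. The inclusion of $M=\widetilde M/\widetilde M_{\ge b}$ into $\overline T_{>0}=\ker(\overline T\to C)$ is a quasi-isomorphism. By Lemma~\ref{lem: bounded}, the kernel of
\[
H(A_q\ot_PM)\to H(A_q\ot_P\overline T)
\]
has dimension at most
\[
h(A_q\ot_PC)\ \le\ \rk A\cdot e_t\cdot\dim H(C)\ =\ e_t\cdot\rk A\sum_{-Z\le j\le0}\varphi(j).
\]
Together with Lemma~\ref{lem: detect}, this shows that the image of $Q\ot_PM$ in $H(A_q\ot_P\overline T)$ has dimension at least the right side of the asserted inequality.

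The unit of $A_q$ gives a commutative square
\[
\begin{array}{ccc}
Q\ot_PH(F)&\longrightarrow&Q\ot_PH(\overline T)\\
\downarrow&&\downarrow\\
H(A_q\ot_PF)&\longrightarrow&H(A_q\ot_P\overline T).
\end{array}
\]
The top arrow is surjective by the choice of $F$, and the map from $Q\ot_PM$ factors through the upper right corner. So the image in question has dimension at most $h(A_q\ot_PF)$. By Lemma~\ref{lem: bounded}(3) and \eqref{eqn: frob} this is at most $\rk F\cdot q^nh(A)$.
\end{proof}

\subsection{The lower bound}

\begin{Prop}\label{prop: lower}
Let $A$ be a punctual algebra. Let $\Lambda>0$ satisfy $\rk A\le\exp\Lambda$ and $8\Lambda\le n$. Then
\[
h(A)\ge\left(\frac{n^2}{2^{12}\Lambda^2}\right)^n\frac{\nu(A)}{n!}.
\]
\end{Prop}

\begin{proof}
Put $R=\exp\Lambda$ and $\rho=(n/8\Lambda)^2$. By Lemma~\ref{lem: rank} we have $R\ge2n\ge4$, and so $1\le\rho\le n^2\le R^2$. Let $\mathsf T_n$ be the Chebyshev polynomial, defined by $\mathsf T_n(\cos\vartheta)=\cos n\vartheta$. There are $\theta_1,\dots,\theta_n\in(0,\rho)$ with
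\[
\prod_{i=1}^n(x+\theta_i)=2(\rho/4)^n\,\mathsf T_n(1+2x/\rho).
\]
We apply Lemma~\ref{lem: basic} with
\[
b=\lfloor q/2t\rfloor,\qquad Z=\lfloor\rho b\rfloor,\qquad z_i=\lfloor\theta_ib\rfloor\quad(1\le i\le n),
\]
divide by $b^{2n+1}$, and let $q\to\infty$ with $t$ fixed. The sums become Riemann sums, and $c$ disappears in the limit because it does not depend on $q$. Using Lemma~\ref{lem: betti}, we obtain
\begin{equation}\label{eqn: limit}
\frac{(2n)!}{n!}(\rho+1)^{n+1}(2t)^n\,h(A)\ \ge\ 2(\rho/4)^n\,e_t\,\big(\tfrac12J_+-R\,J_-\big),
\end{equation}
where
\[
J_+=\int_0^1(x+\rho)^n\,\mathsf T_n(1+2x/\rho)\,dx,\qquad
J_-=\int_{-\rho}^0(x+\rho)^n\,|\mathsf T_n(1+2x/\rho)|\,dx.
\]

Since $|\mathsf T_n|\le1$ on $[-1,1]$, we have $J_-\le\rho^{n+1}/(n+1)\le\rho^nR$. For $y\ge1$ we have $\mathsf T_n(y)\ge\frac12(y+\sqrt{y^2-1})^n$. By concavity, $\log(1+\sqrt2\,u)\ge u\log(1+\sqrt2)\ge0.88\,u$ for $0\le u\le1$. Hence for $x\ge\frac12$,
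\[
\mathsf T_n(1+2x/\rho)\ \ge\ \tfrac12\big(1+\sqrt{2/\rho}\big)^n\ \ge\ \tfrac12\exp\big(0.88\,n/\sqrt\rho\big)\ \ge\ \tfrac12R^7.
\]
So $J_+\ge\rho^nR^7/4$, and
\[
\tfrac12J_+-R\,J_-\ \ge\ \rho^n\big(R^7/8-R^2\big)\ \ge\ \rho^nR^2\ \ge\ \rho^n\,\frac{\rho+1}2.
\]
We substitute this in \eqref{eqn: limit} and use $(2n)!/n!\le4^nn!$ and $\rho+1\le2\rho$. The result is
\[
h(A)\ \ge\ \Big(\frac\rho{64}\Big)^n\frac{e_t}{t^n\,n!}.
\]
Letting $t\to\infty$ gives the assertion.
\end{proof}

\section{Matrix factorizations of small rank}\label{sec: proofs}

\subsection{Reduction to positive characteristic}

\begin{lemma}\label{lem: modp}
Let $k$ be a field of characteristic zero. Let $E,E'$ be matrix factorizations of $w\in k[[x_1,\dots,x_n]]$ such that $E$ is nonzero and reduced and $h(E,E)<\infty$. Then for some prime $p$ there is such a triple $(w,E,E')$ over $\overline{\mathbb F}_p[[x_1,\dots,x_n]]$ with the same ranks and with the same lengths of $\Ext^i(E,E)$ and $\Ext^i(E,E')$ for $i=0,1$.
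\end{lemma}

\begin{proof}
For some $m\ge1$ there are odd endomorphisms $\sigma_1,\dots,\sigma_n$ of $E$ with
\[
\delta_E^2=w,\qquad\delta_{E'}^2=w,\qquad\delta_E\sigma_i+\sigma_i\delta_E=x_i^m.
\]
We regard these as polynomial equations over $k[x]$ in $w$ and the entries of $\delta_E$, $\delta_{E'}$ and $\sigma_i$. For any solution with $E$ reduced, over a power series ring over any field, the modules $\Ext^*(E,E)$ and $\Ext^*(E,E')$ have finite length. Lemma~\ref{lem: artinian}, whose proof does not use that the field is algebraically closed, computes them from $\delta_E$ and $\delta_{E'}$ modulo $(x_1^{2m},\dots,x_n^{2m})$. So their lengths are determined by the ranks of finitely many matrices formed from the coefficients of these truncations.

By Artin approximation \cite[Theorem 1.10]{Ar} there is a solution in the henselization of $k[x]$ at the origin which agrees with the given one modulo $(x_1^{2m},\dots,x_n^{2m})$. It is defined on a pointed \'etale neighborhood of the origin. The neighborhood and the solution descend to a finitely generated $\ZZ$-subalgebra $B\subset k$. Completing along the marked section gives a solution in $B[[x]]$. After inverting finitely many minors in $B$, the ranks above are the same over every residue field of $B$. Reduction modulo a maximal ideal of $B$ now gives the required triple.
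\end{proof}

\subsection{Proof of Theorem \ref{thm: main}}
By Cohen's structure theorem there is a flat local homomorphism $Q\to k[[x_1,\dots,x_n]]$, with $k$ algebraically closed, under which $\fm$ generates the maximal ideal. It preserves ranks and lengths, so we may assume that $Q=k[[x_1,\dots,x_n]]$. Splitting off a contractible summand, we may assume that $E$ is reduced. If $E=0$, both sides of the inequality vanish, so let $E\ne0$. By Lemma~\ref{lem: modp} we may further assume that $k$ has positive characteristic.

Put $A=\End(E)^{op}$, $G=\Hom(E,E')$ and $\Lambda=2\log r$. Then $A$ and $G$ have rank at most $\exp\Lambda$, and $8\Lambda\le n$. Propositions~\ref{prop: upper} and \ref{prop: lower} give
\[
|\chi(E,E')|\ \le\ (11\Lambda)^n\frac{\nu(A)}{n!}\ \le\ \left(\frac{11\cdot2^{12}\Lambda^3}{n^2}\right)^nh(E,E).
\]
Finally, $11\cdot2^{12}\Lambda^3=11\cdot2^{15}(\log r)^3\le2^{19}(\log r)^3$. \qed

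\subsection{Proof of Theorem \ref{thm: rigid}}
A rigid factorization has $h(E,E)=\chi(E,E)$, so it suffices to prove the second statement. Put $r=\rk E$. Since $E$ is nonzero and generically contractible, $r\ge2$. If $16\log r>n$, the bound is clear. Otherwise we apply Theorem~\ref{thm: main} with $E'=E$. As $h(E,E)>0$, it gives $2^{19}C(\log r)^3\ge n^2$. The bound follows because $2^{19}<81^3$. \qed

\subsection{Proof of Corollary \ref{cor: stack}}
We may assume that $n\ge1$. Choose an \'etale atlas of $\cX$, and let $Q$ be its local ring at a generic point of the preimage of $\mathcal Z$. This is a regular local ring of dimension $n$ which contains a field. The pullback of $E$ to $Q$ is not contractible, so the function lies in $\fm$. The pullback is contractible at every nonmaximal prime, so its endomorphism cohomology has finite length. It is rigid by hypothesis, and Theorem~\ref{thm: rigid} applies. \qed

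\end{document}
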